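\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hgt}{\mathrm{ht}}
\DeclareMathOperator{\Spec}{Spec}

\title[Unramified extensions of quadratic fields]
{Construction of quadratic fields whose maximal unramified extension involves every finite group}
\author{Claude}
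\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a set of imaginary quadratic fields of positive density with the following property:
for each field in the set, every finite group is the Galois group of an extension between two of its finite unramified extensions.
\end{abstract}

\maketitle

\section{Introduction}

For a number field $K_0$, let $K_0^{\ur}$ denote its maximal unramified extension.
We say that a profinite group \emph{involves} a finite group $G$ if $G$ is a quotient of one of its open subgroups.
Every finite group $G$ is the Galois group of some unramified extension $K/k$.
Kataoka--Ozaki \cite{KO} use results of this kind to prescribe the Galois module structure of unit groups.
In those results, new primes are ramified over $\Q$ for each new $G$.
Here we ask which finite groups $\Gal(K_0^{\ur}/K_0)$ can involve when $K_0$ is fixed.

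We show that all of them can occur at once, already for quadratic fields.

\begin{thm}\label{thm:main}
There exists an odd squarefree integer $N_0$ with the following property.
Let $m<0$ be a squarefree integer with $N_0\mid m$ and $m\equiv 2\pmod 8$, and put $K_0=\Q(\sqrt m)$.
Then, for every finite group $G$, there exist number fields
\[
K_0\subseteq k\subseteq K\subseteq K_0^{\ur}
\]
such that $K/k$ is Galois and $\Gal(K/k)\simeq G$.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(1)]
These $K_0$ form a positive proportion of all imaginary quadratic fields.
For each of them, $\Gal(K_0^{\ur}/K_0)$ is not virtually prosolvable, its order is divisible by every positive integer, and every finite abelian group embeds in the class group of a finite unramified extension of $K_0$.
The root discriminant of $K$ does not depend on $G$.
\item[(2)]
Unramified $G$-extensions over a base depending on $G$ go back to Fr\"ohlich \cite{Fr}; see also \cite[Proposition 4.2]{KO}.
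For a $p$-group $G$, Ozaki \cite{Oz} and Hajir--Maire--Ramakrishna \cite{HMR} realize $G$ by an entire $p$-class field tower.
It is conjectured that each $G$ is an unramified Galois group over some quadratic field, again depending on $G$ (see \cite{KNS}).
\item[(3)]
Golod--Shafarevich \cite{GS} showed that $K_0^{\ur}/K_0$ can be infinite.
As far as we know, the infinite unramified extensions constructed in the literature, including those of Maire \cite{Ma}, all have virtually prosolvable Galois groups.
Leshin \cite{Le} asks whether a fixed field can have unramified $A_n$-extensions for infinitely many $n$.
Our theorem answers the version of this question for subquotients.
\item[(4)]
We cannot take $k=K_0$, and we do not compute $N_0$.
The proof also applies to $m>0$, but only if the real primes are allowed to ramify.
\end{itemize}
\end{rem}

The proof has three steps.
In Section \ref{sec:tower}, we build an infinite \'etale $2$-tower over a family of curves of genus three.
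The Golod--Shafarevich inequality was applied to curves over finite fields by Frey--Kani--V\"olklein \cite{FKV}, and recently to arithmetic surfaces by Keller--Pagano \cite{KP} and Chenal \cite{Ch}.
Our tower differs in that it moves in a family, and splits over each component of a degenerate fibre.
In Section \ref{sec:Prym}, we pass to the $3$-torsion of Prym varieties along the tower.
The monodromy then involves every finite group, whereas near the degenerate fibre the Galois action is that of a single hyperelliptic curve.
In Section \ref{sec:spec}, we prove a Hilbert irreducibility theorem for such infinite covers in which all new ramification indices are at most two.
Its open image criterion is an elementary form of the arithmetic Lefschetz--Nori theorems of Bost \cite{Bo} and Bost--Charles \cite{BC}.

The steps are combined in Section \ref{sec:proof}.
Section \ref{sec:variants} contains two variants, on tame extensions of $\Q$ and on $S$-units.

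\section{A tower of curves}\label{sec:tower}

\subsection{A Golod--Shafarevich group with finite braid orbit}

Let $\pi$ be the group of words of even length in $\langle s_1,\dots,s_4\mid s_i^2=1\rangle$.
It is free on
\[
a=s_1s_2,\qquad b=s_2s_3,\qquad x=s_1s_2s_3s_4.
\]
Put $c=s_3s_4=a^{-1}x$ and $z=s_1xs_1=bc^{-1}b^{-1}a^{-1}$.
The standard braids $\sigma_i$ $(i=1,2,3)$ act by $(s_i,s_{i+1})\mapsto(s_is_{i+1}s_i,s_i)$.
They fix $x$ and send $(a,b)$ to
\[
(a,ab),\qquad (ab^{-1},b),\qquad (a,bx^{-1}a),
\]
respectively.
Let $\cB\subseteq\mathrm{Aut}(\pi)$ be the group they generate.

\begin{prop}\label{prop:group}
There exist a pro-$2$ group $\Gamma$ that is not virtually nilpotent and a homomorphism $\phi\colon\pi\to\Gamma$ with dense image such that $\phi$ kills $a^2,c^2,x^2,z^2$ and the set $\{\phi\circ\sigma\mid\sigma\in\cB\}$ is finite.
\end{prop}

The proof uses the idea, due to Golod and developed by Ershov--Jaikin-Zapirain \cite{EJ}, of making a small subgroup finite while the whole group stays large.

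\begin{proof}
Define automorphisms $\alpha,\beta$ of $\pi$, both fixing $x$, by
\[
\alpha\colon(a,b)\mapsto(a,aba^{-1}x),\qquad
\beta\colon(a,b)\mapsto(bx^{-1}ab^{-1},b).
\]
A direct calculation shows that $\alpha=\sigma_1\sigma_3^{-1}$, that $\sigma_1$ commutes with $\alpha$ and $\sigma_2$ with $\beta$, and that
\[
\sigma_1\beta\sigma_1^{-1}=\alpha\beta,\qquad \sigma_2\alpha\sigma_2^{-1}=\alpha\beta^{-1}.
\]
Thus $\langle\alpha,\beta\rangle$ is normal in $\cB$, and $\cB=\langle\alpha,\beta\rangle\langle\sigma_1,\sigma_2\rangle$.
It suffices to make the orbit of $\phi$ finite under each of these two subgroups.

Let $\widehat\pi$ be the pro-$2$ completion.
The ring $\F_2[[\widehat\pi]]$ consists of non-commutative power series in $a-1,b-1,x-1$.
We give these variables the degrees $8,1,9$, and for $f\in\widehat\pi$ we write $\deg f$ for the lowest degree occurring in $f-1$.
Both $\alpha(b)b^{-1}$ and $\beta(a)a^{-1}$ have degree at least $9$.
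Hence the operators $\alpha-1$ and $\beta-1$ raise degrees in $\F_2[[\widehat\pi]]$ by at least $8$ and $1$, respectively.
Let $f=f(a,b)$ lie in $H=\langle a,b\rangle$.
Substituting these operators in the expansion of $f$, we find that
\begin{equation}\label{eq:shift}
f(\alpha,\beta)-1\ \text{ raises degrees by at least }\deg f.
\end{equation}

Put $H_j=\{f\in H\mid\deg f\ge j\}$, and let $R_j\subseteq H_j$ represent an $\F_2$-basis of $H_j/H_{j+1}$.
Then $\#R_j\le m_j$, where $\sum_j m_js^j=(1-s-s^8)^{-1}$.
For an integer $j_0$, let $\Gamma$ be the quotient of $\widehat\pi$ by the relators $a^2,c^2,x^2,z^2$ and
\[
f,\qquad f(\alpha,\beta)(a)\,a^{-1},\qquad f(\alpha,\beta)(b)\,b^{-1}\qquad(f\in R_j,\ j\ge j_0).
\]
The first four relators have degree at least $16$, and those attached to $R_j$ have degree at least $j$.
For $s=0.81$ we have $s+s^8<1$ and $1-s-s^8-s^9+4s^{16}<0$.
We may therefore choose $j_0$ so that
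\[
1-s-s^8-s^9+4s^{16}+3\sum_{j\ge j_0}m_js^j<0.
\]
By the weighted Golod--Shafarevich inequality \cite[Section 4]{Er}, the Hilbert series of $\F_2[[\Gamma]]$ then diverges at $s$.
So $\Gamma$ is not $2$-adic analytic, by Lazard's criterion, and in particular it is not virtually nilpotent.

The sets $R_j$ with $j\ge j_0$ generate $H_{j_0}$ modulo every $H_i$.
By continuity and \eqref{eq:shift}, the natural map $\phi$ therefore satisfies $\phi(f)=1$ and $\phi\circ f(\alpha,\beta)=\phi$ for all $f\in H_{j_0}$.
As $H_{j_0}$ has finite index in $H$, the orbit under $\langle\alpha,\beta\rangle$ is finite.
The group $\langle\sigma_1,\sigma_2\rangle$ fixes $x$ and preserves $H$, and $\phi(H)$ is finite.
Hence the orbit under this group is finite too.
\end{proof}

\subsection{A gluing lemma}

Analytic spaces over a finite extension $E$ of $\Q_p$ are understood in the sense of Berkovich.
We need the following simple form of Harbater's patching \cite{Ha}.

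\begin{lem}\label{lem:glue}
Let $f\colon X\to V$ be a projective morphism of $E$-varieties and $o\in V(E)$ a smooth point.
Suppose that $f^{-1}(o)$ is the union of two curves $C_\pm$ meeting in finitely many points $y_j$.
Then there exist arbitrarily small open neighborhoods $U_\pm$ of $C_\pm^{\an}$ and $N_j$ of $y_j$ in $X^{\an}$, and a closed polydisc $D\subseteq V^{\an}$ around $o$, such that
\[
U_+\cap U_-=\bigsqcup_j N_j,\qquad f^{-1}(D)\subseteq U_+\cup U_-.
\]
Every finite \'etale cover of $f^{-1}(D)$ comes from $X\times_V\Spec\cO(D)$.
\end{lem}

\begin{proof}
The space $X^{\an}$ is Hausdorff.
Choose small disjoint $N_j$, and small disjoint neighborhoods $U'_\pm$ of the compact sets $C_\pm^{\an}\setminus\bigcup N_j$.
Put $U_\pm=U'_\pm\cup\bigcup N_j$.
The polydisc exists because $f^{\an}$ is a closed map.
The last assertion is GAGA over an affinoid algebra \cite{Ko}.
\end{proof}

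\subsection{Construction of the tower}

Let $u$ be the coordinate on $\PP^1$ and $\tau$ a parameter. Put
\[
q=1+u^2,\qquad h=2u(1-u^2),\qquad h_\pm=(2u\mp\tau q)(1-u^2\mp\tau q).
\]
We regard $q$ as a binary form of degree two, and $h,h_\pm$ as forms of degree four.
Consider the family of double covers of $\PP^1$
\[
Y_\tau\colon\quad w^2=h_+h_-.
\]
It is smooth of genus three over $T=\A^1_\Q\setminus\{\tau^2=0,\frac12,1\}$.
The fibre $Y_0$ consists of the two rational curves $w=\pm h$, meeting at four rational nodes over $u=0,\infty,\pm1$.

\begin{prop}\label{prop:tower}
There exist a smooth geometrically connected curve $B/\Q$ and an \'etale map $B\to T\cup\{0\}$ whose fibre over $0$ is one rational point, again denoted by $0$.
There also exist a finitely generated pro-$2$ group $Q=\varprojlim Q_n$ that is not virtually abelian, and compatible $Q_n$-torsors $Y^{(n)}\to Y_B$, with the following properties.
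\begin{itemize}
\item[(1)] The geometric fibres of $Y^{(n)}\to B$ are connected.
\item[(2)] The family $Y_{B\setminus\{0\}}\to B\setminus\{0\}$ has a smooth proper model over some $\Z[1/N]$ to which all the torsors extend.
\item[(3)] For every prime $p$, each component of $Y_0$ has an open neighborhood in $(Y_B\otimes\Q_p)^{\an}$ over which all the torsors are trivial.
\end{itemize}
\end{prop}

\begin{proof}
We begin over $\C$.
The functions $\xi=4u^2/q^2$ and $\eta=hw/q^4$ define a Galois cover of degree four from $Y_\tau$ to
\[
X_\tau\colon\quad \eta^2=\xi(1-\xi)(\xi-\tau^2)(1-\xi-\tau^2).
\]
It is ramified only over the two points at infinity, with index two.
Take $\tau>0$ small, and let $s_1,\dots,s_4$ be the standard loops around $0,\tau^2,1-\tau^2,1$.
Then $\pi$ is the fundamental group of the affine curve $X_\tau$, and $x,z$ are the loops at infinity.
Since $\phi$ kills $x^2$ and $z^2$, it induces a homomorphism
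\[
\phi_1\colon\pi_1(Y_\tau(\C))\longrightarrow\Gamma_1
\]
with dense image in an open subgroup $\Gamma_1$ of $\Gamma$.

The vanishing cycles of $Y_\tau$ lie over small circles around $u=0,\infty,\pm1$.
Their images in the $\xi$-line wind twice around $\{0,\tau^2\}$ or $\{1-\tau^2,1\}$, so in $\pi$ they are conjugate to $a^{\pm2}$ or $c^{\pm2}$.
Hence $\phi_1$ factors through the fundamental group of the dual graph of $Y_0$.
In other words, it is given by a $\Gamma_1$-torsor on $Y_0$ obtained by gluing two trivial torsors at the nodes.
This torsor is defined over $\Q$.
By proper base change it extends uniquely to $Y_{\Q[[\tau]]}$, and so it gives a homomorphism
\[
\psi\colon\pi_1(Y_{\Q((\tau))})\longrightarrow\Gamma_1.
\]
On the geometric fundamental group $\Delta$, which is the profinite completion of $\pi_1(Y_\tau(\C))$, the map $\psi$ agrees with $\phi_1$.

Now $\Delta$ is a normal subgroup of $\pi_1(Y_T)$ with quotient $\pi_1(T)$.
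Let $\cG$ be the closed subgroup of those $\gamma\in\pi_1(Y_T)$ for which there is an element $\Phi(\gamma)\in\Gamma_1$ with
\begin{equation}\label{eq:Phi}
\phi_1(\gamma\delta\gamma^{-1})=\Phi(\gamma)\phi_1(\delta)\Phi(\gamma)^{-1}\qquad(\delta\in\Delta).
\end{equation}
Let $Q$ be the quotient of $\Gamma_1$ by its center.
It is not virtually abelian, by Proposition \ref{prop:group}, and \eqref{eq:Phi} defines a continuous homomorphism $\Phi\colon\cG\to Q$.

The group $\cG$ contains the image of $\pi_1(Y_{\Q((\tau))})$, on which $\Phi$ is induced by $\psi$.
In particular it contains $\Delta$ and surjects onto $\Gal(\overline\Q/\Q)$.
Moreover, $\pi_1(T(\C))$ acts on $\pi$ through $\cB$, up to inner automorphisms.
By Proposition \ref{prop:group}, the orbit of $\phi_1$ consists of finitely many $\Gamma_1$-conjugacy classes.
It follows that $\cG$ is open.
It corresponds to a connected finite \'etale cover of $T$ with a $\Q((\tau))$-point.
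We obtain $B$ by adding the corresponding rational point over $\tau=0$.

The homomorphism $\Phi$ defines the torsors $Y^{(n)}$ over $B\setminus\{0\}$.
They extend over $0$ because they do so over $\Q[[\tau]]$.
Since $\Phi(\Delta)=Q$, we have (1).

Next, $\Phi$ is determined by the conjugation action on the maximal pro-$2$ quotient of $\Delta$.
This action is the monodromy of the family $Y\times_BY\to Y$, pointed by the diagonal.
Take a smooth proper model over a base that is smooth over $\Z[1/N]$, with $N$ even.
By the specialization theorem, the action is unramified at the generic points of the fibres over $\Spec\Z[1/N]$.
Purity then gives (2); see \cite[X.3]{SGA} for both theorems.

Finally, apply Lemma \ref{lem:glue} to $Y_B\otimes\Q_p$ at $0$.
Glue trivial torsors on $U_+$ and $U_-$ along the $N_j$, using the same elements of $\Gamma_1$ as at the nodes.
Doing this for all finite quotients of $\Gamma_1$, we obtain a homomorphism $\psi_D\colon\pi_1(Y_{\cO(D)})\to\Gamma_1$.
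It agrees with $\psi$ on $Y_0$, hence over $\Q_p[[\tau]]$, and hence it restricts to $\phi_1$ on $\Delta$.
By \eqref{eq:Phi}, it induces $\Phi$.
Thus the $Y^{(n)}$ are the glued torsors over $D$, and (3) follows.
\end{proof}

\section{Prym local systems}\label{sec:Prym}

\subsection{Definition}

Let $M\subseteq B\times\A^{11}$ be the open set of pairs $(\tau,g)$, where $g$ is a separable binary form of degree $10$ prime to $h_+h_-$.
It is a smooth geometrically connected variety over $\Q$.
Adjoin $\sqrt{h_+},\sqrt{h_-},\sqrt g$ to $\PP^1_M$, and let $Z$ be the quotient by the simultaneous change of the three signs.
Then $Z$ is finite and flat of degree four over $\PP^1_M$, and it maps to $Y$ by $w=\sqrt{h_+}\sqrt{h_-}$.
Let $\iota$ be the involution $\sqrt g\mapsto-\sqrt g$.

For $\tau\ne0$, the fibre of $Z$ is a smooth double cover of $Y_\tau$, branched at the $20$ points where $g=0$.
For $\tau=0$, it consists of two copies of
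\[
W_g\colon\quad v^2=hg,
\]
meeting transversally at the four Weierstrass points where $h=0$.

Put $Z^{(n)}=Z\times_{Y_B}Y^{(n)}$.
Let $f_n\colon Z^{(n)}\to M$ be the projection, and define
\[
\cV_n=(R^1f_{n*}\F_3)^{\iota=-1}.
\]

\begin{lem}\label{lem:lisse}
The sheaf $\cV_n$ is locally constant on $M$.
Its stalk at $(0,g)$ is the direct sum of copies of $H^1(W_g,\F_3)$, one for each component of the fibre of $Z^{(n)}$.
The open set $\{\tau\ne0\}$ of $M$ has a model over some $\Z[1/N]$ on which all the $\cV_n$ are locally constant.
\end{lem}

\begin{proof}
Put $d=\#Q_n$.
For $\tau\ne0$, the Riemann--Hurwitz formula shows that the stalk has dimension $4d+20d$.
For $\tau=0$, the fibre consists of $2d$ copies of the genus six curve $W_g$.
The involution acts trivially on its dual graph, and by $-1$ on $H^1(W_g,\F_3)$.
This gives the stated stalk, whose dimension is also $24d$.
Since $f_n$ is proper and flat with connected reduced geometric fibres, the specialization maps on $H^1$ are injective \cite[X.2]{SGA}.
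They are therefore bijective on $\cV_n$.
The last assertion follows from Proposition \ref{prop:tower}(2), by spreading out the single morphism $Z\to Y$.
\end{proof}

Let $\varrho\colon\pi_1(M)\to\Pi$ be the surjection onto the joint monodromy group of all the $\cV_n$.

\subsection{Monodromy}

We produce elementary matrices from Dehn twists, as is done for Prym representations in \cite{Lo}.

\begin{prop}\label{prop:mono}
The group $\Pi$ involves every finite group.
\end{prop}

\begin{proof}
Fix $n$ and a complex point $\tau\neq0$ of $B$, and put $\Sigma=\C\setminus\{h_+h_-=0\}$.
Adjoining $\sqrt{h_+}$ to $Y^{(n)}_\tau$ gives an unramified cover of $\Sigma$ of degree $4d$, where $d=\#Q_n$.
Let $\rho$ be the part of its permutation module over $\F_3$ that is odd under the change of sign of $\sqrt{h_+}$.
It has a basis $b_1,\dots,b_{2d}$ which $\pi_1(\Sigma)$ permutes up to sign.
Let $R\subseteq\mathrm{End}(\rho)$ be the image of $\F_3[\pi_1(\Sigma)]$.

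Take $g$ monic with all its roots in a disc $O\subseteq\Sigma$.
We identify the stalk of $\cV_n$ with $H_1(Z^{(n)}_{\tau,g},\F_3)^{\iota=-1}$.
Above $O$, the curve consists of $2d$ copies of the surface $O'\colon v^2=g(u)$.
So we have classes $e\otimes b$ for $e\in H_1(O',\F_3)$ and $b\in\rho$, with intersection numbers
\[
\langle e\otimes b_k,e'\otimes b_l\rangle=\delta_{kl}\langle e,e'\rangle.
\]
Choose three disjoint subdiscs of $O$, each containing three roots.
In the $i$-th one, let $\varepsilon_i$ be a circle around the first two roots, and $\varepsilon_i'$ a circle around the last two.
Their lifts $e_i,e'_i$ to $O'$ can be oriented so that
\[
\langle e_i,e_j\rangle=\langle e_i',e_j'\rangle=0,\qquad\langle e_i',e_j\rangle=\delta_{ij}.
\]
In particular, $L=\bigoplus_{i=1}^3e_i'\otimes\rho$ is a subspace isomorphic to $\rho^{\oplus3}$.

Let $\gamma$ bound a disc in $\Sigma$ that contains an even number of roots.
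The Dehn twist about $\gamma$ is realized by a loop of monic polynomials $g$.
Its monodromy $T_\gamma$ is the product of the twists about the $4d$ lifts of $\gamma$.
These lifts come in pairs with opposite classes $\pm\gamma_k$, so, for a suitable direction of the twist,
\[
T_\gamma(y)=y+2\sum_{k=1}^{2d}\langle y,\gamma_k\rangle\gamma_k.
\]

For $i\ne j$, take for $\gamma$ the band sum of $\varepsilon_i$ and $\varepsilon'_j$.
We let the band either stay in $O$ or run once along a standard generator of $\pi_1(\Sigma)$.
Let $r\in R$ be $1$ or the image of that generator, accordingly.
Then $\gamma_k=e_i\otimes b_k\pm e_j'\otimes rb_k$, with a sign independent of $k$.
The classes $e_i\otimes b_k$ and $e_j'\otimes b_l$ are all mutually orthogonal.
Hence $T_\gamma T_{\varepsilon_i}^{-1}T_{\varepsilon_j'}^{-1}$ preserves $L$ and acts on it by
\[
e_l'\otimes b\longmapsto e_l'\otimes b\pm\delta_{li}\,e_j'\otimes rb.
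\]
This is the elementary matrix $E_{ji}(\pm r)$.
By the commutator relations, these matrices generate the whole elementary group $E_3(R)$.
If $\rho\otimes\overline\F_3$ has an irreducible constituent of dimension $\nu$, then $R$ surjects onto $M_\nu(\F)$ for a finite field $\F$.
In that case $\Pi$ involves $\mathrm{SL}_{3\nu}(\F)$, and hence the symmetric group $S_\nu$.

It remains to see that $\nu$ is unbounded as $n$ varies.
On the subgroup of index two of $\pi_1(\Sigma)$ corresponding to $Y_\tau$, the module $\rho$ contains a quadratic twist of the regular representation of $Q_n$.
Suppose that all irreducible representations of all $Q_n$ over $\overline\F_3$ had dimension at most $\nu$.
They are monomial, so the image of each has an abelian subgroup of index at most $\nu!$.
The intersection of the open subgroups of $Q$ of index at most $\nu!$ would then be abelian.
It is open because $Q$ is finitely generated.
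This contradicts Proposition \ref{prop:tower}.
\end{proof}

\subsection{Good points}

The following definition makes sense for any smooth variety $M/\Q$ and any continuous surjection $\varrho\colon\pi_1(M)\to\Pi$.
Let $E/\Q_p$ be a finite extension.
We call a point of $M(E)$ \emph{good} if there is a polydisc $D$ around it such that every finite cover of $M$ defined by $\varrho$ splits over $D$ after an unramified extension of $E$.
Here $D$ is not allowed to depend on the cover.
The good points form an open subset of $M(E)$, stable under $\mathrm{Aut}(E/\Q_p)$.

We return to our $M$.
A binary form $g$ of even degree over $E$ is called \emph{split} if $hg$ is separable and $\Gal(\overline E/E)$ acts trivially on $H^1(W_g\otimes\overline E,\F_3)$.

\begin{prop}\label{prop:good}
If $g$ is a split form of degree $10$ over $E$, then the point $o=(0,g)\in M(E)$ is good.
\end{prop}

\begin{proof}
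Let $W_\pm$ be the components of the fibre $Z_o$.
By the Hochschild--Serre sequence, each class in $H^1(W_\pm\otimes\overline E,\F_3)$ is represented by an $\iota$-odd class of torsors on $W_\pm$.
Such a torsor is trivial at the nodes, since $\iota$ fixes them.
It therefore extends to $Z_o$.
By proper base change it extends over an \'etale neighborhood of $o$, and hence over an analytic neighborhood.
The extension is trivial near each node.

There are only finitely many of these torsors.
By Lemma \ref{lem:glue} and Proposition \ref{prop:tower}(3), we can choose $U_\pm\supseteq W_\pm^{\an}$ and $D$ so that
\begin{itemize}
\item each of these torsors is defined on $U_+\cup U_-$ and trivial on $U_+\cap U_-$, and
\item every $Z^{(n)}\to Z$ splits over $U_+$ and over $U_-$.
\end{itemize}
Over $D$, the space $Z^{(n)}$ is then covered by disjoint copies of $U_+$ and disjoint copies of $U_-$.
Put one of our torsors on a single copy, put the trivial torsor on all other copies, and glue.
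By Lemma \ref{lem:glue}, this gives a section of $R^1f_{n*}\F_3$ over $\Spec\cO(D)$.
By Lemma \ref{lem:lisse}, the odd parts of these sections span the stalk of $\cV_n$ at $o$.
Thus $\cV_n$ is constant on $D$ for every $n$.
\end{proof}

We now find split forms over fields with little ramification.

\begin{prop}\label{prop:split}
A split form of degree $10$ exists over a finite unramified extension of each of the following fields:
\[
\Q_p\ \ (p\ge5),\qquad \Q_3(\sqrt{-3}),\qquad \Q_2(\sqrt2),\qquad \Q_2(\mu_3,\sqrt[3]2).
\]
\end{prop}

\begin{proof}
Let $E$ be the field in question.
We enlarge it by unramified extensions as needed, and in particular we assume $\mu_3\subseteq E$.
Then $g$ is split exactly when the Jacobian $J$ of $W_g$ has $J[3]$ rational.
If a family of forms over $E[\epsilon]$ has $J[3]$ rational over $E((\epsilon))$, then its members are split for all small $\epsilon\in E^\times$, by the implicit function theorem.

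We first show that the degree of a split form can be raised by two.
Write $hg=\kappa u+O(u^2)$.
Take an elliptic curve $v^2=u(u-\lambda_1)(u-\lambda_2)$ over $E$ with rational $3$-torsion, such as the Tate curve with parameter $p^6$.
Consider the form
\[
g\cdot(u-\kappa\lambda_1\epsilon^2)(u-\kappa\lambda_2\epsilon^2).
\]
Its curve has a stable model over $E[[\epsilon]]$, whose special fibre is $W_g$ with this elliptic curve attached at one point.
So $J[3]$ is \'etale over $E[[\epsilon]]$ with constant special fibre, as required.
It now suffices to find a split form of degree at most $10$.

For odd $p$ we take $g=q$.
The curve $v^2=2u(1-u^4)$ has good reduction, which settles the case $p\ge5$.
For $p=3$, let $\zeta$ be a primitive eighth root of unity, and consider the automorphism $\omega\colon(u,v)\mapsto(\zeta^2u,\zeta v)$.
It acts on the differentials with eigenvalues $\zeta$ and $\zeta^3$.
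The endomorphism $\vartheta=\omega+\omega^3$ of $J$ satisfies $\vartheta^2=-2$, and acts on the tangent space by the scalar $\zeta+\zeta^3\equiv\pm1\pmod 3$.
The Rosati involution sends $\vartheta$ to $-\vartheta$.
Hence the finite flat group scheme $J[3]$ is the product of its two $\vartheta$-eigenspaces, one of which is \'etale, and the other is its Cartier dual.
Therefore $J[3]$ is unramified over $\Q_3(\sqrt{-3})$.

For $p=2$, write $h=l_1l_2l_3l_4$ with rational linear forms $l_j$.
Let $l_j'$ be a rational linear form not proportional to $l_j$.
Over $\Q_2(\sqrt2)$ we use
\[
g=q\prod_{j=1}^4(l_j+\epsilon_jl_j').
\]
When all $\epsilon_j$ vanish, the curve is the conic $v^2=1+u^2$ with four pairs of points identified.
In the coordinate $u+v$ on the conic, the pairs are
\[
\{0,\infty\},\qquad\{1,-1\},\qquad\{1\pm\sqrt2\},\qquad\{-1\pm\sqrt2\}.
\]
The cross-ratio of any two of these pairs is a $2$-adic unit.
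Indeed, the points of the last three pairs are units, and for any two of those pairs the four differences have the same valuation.

The smoothing parameter of the $j$-th node is $\epsilon_j^2$ times a unit.
By Mumford's uniformization and the formula for its periods \cite{MD,Ic}, the Jacobian is the quotient of $\mathbb G_m^4$ by a period matrix $(q_{jk})$ over $E[[\epsilon_1,\dots,\epsilon_4]]$ of the following form.
For $j\ne k$, the constant term of $q_{jk}$ is one of the above cross-ratios.
The quotient $q_{jj}/\epsilon_j^2$ is a unit, say with constant term $\kappa_j$.
Now put $\epsilon_j=\kappa_j\epsilon^3$.
After an unramified extension of $E$, all the $q_{jk}$ are cubes in $E((\epsilon))$, so $J[3]$ is rational.

For the last field we use $g=\prod_j(l_j+\epsilon^3l_j')$.
The special fibre $v^2=h^2$ is split and totally degenerate.
So the periods lie in $\Q_2((\epsilon^3))^\times$, and they become cubes in $\Q_2(\sqrt[3]2)((\epsilon))$.
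\end{proof}

\section{Specialization}\label{sec:spec}

In this section, $M$ is any smooth geometrically connected quasi-projective variety over $\Q$ of positive dimension, and $\varrho\colon\pi_1(M)\to\Pi$ is a continuous surjection onto a profinite group.
A closed point $P$ with residue field $F$ gives a homomorphism $\varrho_P\colon\Gal(\overline F/F)\to\Pi$.
Let $L_P$ be the fixed field of its kernel.

\begin{prop}\label{prop:spec}
Let $S$ be a finite set of primes, and let $E_p/\Q_p$ be a finite Galois extension for each $p\in S$.
We assume the following.
\begin{itemize}
\item[(a)] A dense open subset of $M$ has a model over some $\Z[1/N]$ to which all the covers defined by $\varrho$ extend as finite \'etale covers.
\item[(b)] There is a good point over $E_p$ for each $p\in S$, and over an unramified extension of $\Q_p$ for each $p\notin S$.
\end{itemize}
Then there exists a closed point $P$ of $M$ with the following properties.
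\begin{itemize}
\item[(1)] The image of $\varrho_P$ is open in $\Pi$.
\item[(2)] For $p\in S$, every embedding $L_P\to\overline\Q_p$ has image in $E_p^{\ur}$.
\item[(3)] For $p\notin S$, the ramification indices of $p$ in $L_P$ are at most two, and almost all $p$ are unramified.
\end{itemize}
\end{prop}

\subsection{Reduction to a curve}\label{ss:curve}

Replace $M$ by the open subset in (a).
The integral points of a smooth model are good, since a finite \'etale cover splits on a residue disc after an unramified extension.
So any fixed closed point of $M$ provides good points over unramified fields for almost all $p$.
For each remaining $p$, and each $p\in S$, we approximate the point in (b) by one that is algebraic over $\Q$.

Choose a smooth projective compactification of $M$ with normal crossings boundary.
Cut it by hypersurfaces of large degree that pass through these finitely many closed points and are transversal to the boundary strata.
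By the Lefschetz theorem \cite[Theorem 1.1]{EK}, we obtain a smooth geometrically connected curve $C\subseteq M$ such that $\pi_1(C)\to\pi_1(M)$ is surjective.
It again satisfies (a) and (b).

Shrinking $C$, we choose a finite \'etale map $y$ from $C$ onto an open subset of $\A^1$.
Let $g_C$ be the genus of $C$.
We enlarge $N$ so that the following hold.
\begin{itemize}
\item $C$ has a model $\cC=\overline\cC\setminus\partial$, where $\overline\cC$ is smooth and projective and $\partial$ is finite and \'etale over $\Z[1/N]$.
\item The map $y\colon\cC\to\A^1_{\Z[1/N]}$ is \'etale, and $\varrho$ factors through $\pi_1(\cC)$.
\item $N$ is divisible by the primes in $S$ and by all $p$ with $p^2\le6g_C+6$.
\end{itemize}
For $p\mid N$ outside $S$, let $E_p$ be an unramified field over which $C$ has a good point.
For every $p\mid N$, fix a non-empty, compact, open, Galois stable set $\Omega_p\subseteq C(E_p)$ of good points.
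By compactness there is a radius $r_p\le1$ with the following property: around each point of $\Omega_p$ there is a closed disc, mapped by $y$ isomorphically onto a disc of radius $r_p$, on which all our covers split geometrically.

A closed point $P$ of $C$ with residue field $F$ is called \emph{admissible} if it lies in $\cC(\cO_F[1/N])$ and, for each $p\mid N$, all its images in $C(\overline\Q_p)$ lie in $\Omega_p$.
For such a point, $L_P/F$ is unramified at the finite primes not dividing $N$, and every embedding of $L_P$ into $\overline\Q_p$ lands in $E_p^{\ur}$ for $p\mid N$.
It therefore suffices to find an admissible $P$ such that $\varrho_P$ has open image and $F$ has ramification indices at most two outside $N$.

\subsection{A criterion for open image}

Let $\hgt$ denote the absolute logarithmic height.
For an admissible point $P$, put
\[
\mu(P)=\frac1{[F:\Q]}\sum_{\mathfrak p}\log \mathrm N\mathfrak p.
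\]
The sum runs over the primes $\mathfrak p\nmid N$ of $F$ for which the subfield $\Q_p(y(P))$ of $F_{\mathfrak p}$ is ramified over $\Q_p$.

\begin{lem}\label{lem:open}
There is a constant $c_0>0$, depending only on the choices in Subsection \ref{ss:curve}, such that $\varrho_P$ has open image whenever $P$ is admissible and
\[
\mu(P)>c_0(\hgt(y(P))+1).
\]
\end{lem}

\begin{proof}
Put $b=y(P)$ and $e=[F:\Q]$.
For a place $w$ of $F$, let $|\cdot|_w$ extend the usual absolute value of $\Q$, and put $n_w=[F_w:\Q_w]/e$.
We define a radius $r_w$ as follows.
It is $r_p$ if $w\mid p\mid N$, and $1$ at the other finite places.
At an archimedean place, it is half the minimum of $1$ and the distance from $b$ to $\A^1\setminus y(C)$.
By Liouville's inequality, there is a constant $c_0$ such that
\[
\lambda:=-\sum_wn_w\log r_w\le c_0(\hgt(b)+1).
\]
So we may assume $\mu(P)>\lambda$.

Suppose that the image of $\varrho_P$ lies in an open subgroup of index $d\ge4e^2$.
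We have to bound $d$.
The subgroup defines a connected finite \'etale cover $\cC'\to\cC$ of degree $d$, with a point $P'\in\cC'(\cO_F[1/N])$ above $P$.
Choose $\varphi_1,\dots,\varphi_d\in\cO(\cC')$ linearly independent over $\Q(y)$, and expand them at $P'$ in $F[[y-b]]$.
At each $w$, these series converge and are bounded on $|y-b|_w<r_w$.
At the finite places not dividing $N$, their coefficients are integral.

Let $l$ be a large integer, and put $k_0=\lfloor\sqrt d\,l\rfloor$.
We look for a non-zero function
\[
\Psi=\sum_{i=1}^d\sum_{j=0}^{l-1}a_{ij}y^j\varphi_i\qquad(a_{ij}\in\Z)
\]
that vanishes to order at least $k_0$ at $P'$.
This is a system of $k_0$ linear equations over $F$ in $dl\ge 2ek_0$ unknowns.
By Cauchy's estimates, each equation has height at most
\[
H=k_0\lambda+l(\hgt(b)+1)+O(1).
\]
Here and below, the error terms refer to $l\to\infty$ with $\cC'$ fixed.
Siegel's lemma \cite[Section 2.9]{BG} gives a solution with
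\[
\log\max|a_{ij}|\le\frac{ek_0}{dl-ek_0}\bigl(H+\log(dl)\bigr)\le c_1l+o(l),
\qquad c_1=2e(\lambda+\hgt(b)+1).
\]

Write $\Psi=\gamma(y-b)^k+\cdots$ with $\gamma\ne0$ and $k\ge k_0$.
At every place, $|\gamma|_w$ is at most $r_w^{-k}$ times the supremum of $|\Psi|_w$ on the disc.
At a prime $\mathfrak p$ occurring in $\mu(P)$, we can do better.
Let $\breve\Z_p$ be the completed maximal unramified extension of $\Z_p$.
Since $\cC'\to\A^1$ is \'etale, $\Psi$ is given on the residue disc of $P'$ by a series in $\breve\Z_p[[y-y_0]]$, for some $y_0\in\breve\Z_p$.
It therefore also vanishes to order $k$ at a conjugate $b'\ne b$ of $b$ over $\breve\Z_p$.
Consequently
\[
|\gamma|_{\mathfrak p}\le|b-b'|_{\mathfrak p}^k\le|b-y_0|_{\mathfrak p}^k,
\]
so that $\gamma$ is divisible by $\mathfrak p^k$.
The product formula now yields
\[
0\le k(\lambda-\mu(P))+(c_1+\hgt(b)+1)l+o(l).
\]
Letting $l\to\infty$, we obtain $\sqrt d\,(\mu(P)-\lambda)\le c_1+\hgt(b)+1$.
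The right hand side does not depend on $d$.
\end{proof}

\subsection{Construction of the point}

\begin{proof}[Proof of Proposition \ref{prop:spec}]
We use Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB}.
For a smooth surjective $\Z[1/N]$-scheme with geometrically irreducible generic fibre, it gives an integral point all of whose $p$-adic conjugates lie in prescribed non-empty Galois stable open sets of $E_p$-points, for $p\mid N$.
So admissible points exist.
By removing earlier points from the open sets, we see that there are infinitely many.
Let $D_0\subseteq\cC$ be the divisor formed by finitely many of them, of large total degree $n$.
In particular we require $n>4c_0\deg y$.

The module $\Lambda=H^0(\overline\cC,\cO(D_0-\partial))$ is free over $\Z[1/N]$ of rank $r=n-\deg\partial+1-g_C$, and its formation commutes with base change.
For $f\in\Lambda$, let $D(f)$ be the zero divisor of the section $1+f$ of $\cO(D_0)$.
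It has degree $n$ on every fibre and does not meet $\partial$.
If $f$ is small at all $p\mid N$, then by Hensel's lemma $D(f)_\Q$ is reduced and all its points are admissible.

Let $\cT\subseteq\A^r_{\Z[1/N]}$ be the closed set of those $f$ for which $D(f)$ has a geometric point of multiplicity at least three.
If $f\bmod p$ does not lie in $\cT$, then $p$ has ramification indices at most two in the residue fields of $D(f)_\Q$.
A triple zero at a given point imposes three independent conditions, so $\cT_\Q$ has codimension at least two.

Next let $p\nmid N$.
The curve $\cC_{\F_p}$ has at most $(2g_C+2)p^j$ closed points of degree $j$.
A triple zero at such a point forces $3j\le n$, and confines $f$ to an affine subspace of dimension at most $\max(r-3j,g_C)$.
Hence, for $n$ large independently of $p$,
\[
\frac{\#\cT(\F_p)}{p^r}\le(2g_C+2)\Bigl(\frac1{p^2-1}+2p^{\,n/3+g_C-r}\Bigr)\le\frac{6g_C+6}{p^2}<1.
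\]
Choose a basis of $\Lambda$ whose $\Z$-span consists of elements that are small at all $p\mid N$.
By Ekedahl's sieve \cite{Ek}, the elements of this span that avoid $\cT$ modulo every $p\nmid N$ have density $\prod_{p\nmid N}(1-\#\cT(\F_p)/p^r)>0$.
In particular they are Zariski dense.

Choose a reduced divisor $D_1$ on $C$ of degree $n_1$ with $n/4\le n_1\le n/3$, for example a union of fibres of $y$.
By Riemann--Roch, the $f\in\Lambda\otimes\Q$ with $D(f)\ge2D_1$ form a non-empty affine space.
On this space, a triple zero imposes one condition at a point of $D_1$, and three conditions at any other point.
So the space contains an element $f_1\notin\cT$.
By Zariski density, we can now choose $f_2\in\Lambda$ with the following properties:
\begin{itemize}
\item $f_2$ is small at all $p\mid N$ and avoids $\cT$ modulo all $p\nmid N$;
\item $D(f_2)_\Q$ does not meet $D_1$;
\item the line through $f_1$ and $f_2$ does not meet $\cT_{\overline\Q}$.
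\end{itemize}

Put $f^{(t)}=(1-t)f_1+tf_2$.
This line avoids $\cT$ modulo almost all primes.
Let $t$ be a large prime number that is congruent to $1$ modulo a sufficiently divisible integer.
Then $f^{(t)}$ is close to $f_2$ at the remaining primes and at those dividing $N$.
Thus $f^{(t)}$ lies in $\Lambda$ and has the first property listed for $f_2$.
All points $P$ of $D(f^{(t)})_\Q$ are therefore admissible, with ramification indices at most two outside $N$.

It remains to apply Lemma \ref{lem:open} to one of them.
On the $t$-adic residue disc of a geometric point $P_1$ of $D_1$, the section $1+f^{(t)}$ has the form
\[
(\text{unit})\cdot(y-y(P_1))^2+t\cdot(\text{unit})
\]
in $\breve\Z_t[[y-y(P_1)]]$.
So at its two zeros, $y-y(P_1)$ takes the roots of an Eisenstein polynomial as values.
It follows that
\[
\sum_P\deg(P)\mu(P)\ge n_1\log t.
\]
On the other hand, take the norm of $1+f^{(t)}$ to $\Q(y)$ and clear its fixed denominator.
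The result is a polynomial in $y$ whose roots are the $y(P)$, and whose coefficients are polynomials in $t$ of degree at most $\deg y$.
Hence
\[
\sum_P\deg(P)(\hgt(y(P))+1)\le(\deg y)\log t+O(1).
\]
Since $n_1>c_0\deg y$, some $P$ satisfies the inequality of Lemma \ref{lem:open} when $t$ is large.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

If a profinite group involves every finite group, then so does each open subgroup.
Indeed, a simple group $A_n$ that it involves is involved either in a given open normal subgroup or in the finite quotient, and the latter is impossible for large $n$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Proposition \ref{prop:spec} to the pair $(M,\varrho)$ of Section \ref{sec:Prym}.
We take $S=\{2,3\}$, and let $E_2$ and $E_3$ be large unramified extensions of $\Q_2(\sqrt2)$ and $\Q_3(\sqrt{-3})$.
Assumption (a) holds by Lemma \ref{lem:lisse}, and (b) holds by Propositions \ref{prop:good} and \ref{prop:split}.
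Let $P$ be the resulting point and $F$ its residue field.
Let $N_0$ be the product of the odd primes that ramify in $L_P$.

Let $K_0=\Q(\sqrt m)$ be as in the statement.
We claim that, for each prime $p$, every embedding of $L_P$ into $\overline\Q_p$ lands in $\Q_p^{\ur}(\sqrt m)$.
This is clear for $p\nmid2N_0$.
For $p\mid N_0$, the ramification index is at most two, and $\Q_p^{\ur}(\sqrt m)$ is the unique quadratic extension of $\Q_p^{\ur}$.
For $p=2$, we have $m/2\equiv1\pmod4$, so that $\Q_2^{\ur}(\sqrt m)=\Q_2^{\ur}(\sqrt2)$.
This proves the claim, and therefore
\[
L_P\subseteq K_0^{\ur}.
\]
The group $\Gal(L_PK_0/FK_0)$ is an open subgroup of $\Pi$.
By Proposition \ref{prop:mono}, it involves every finite group, and the theorem follows.
\end{proof}

\begin{rem}
By enlarging $S$, we can make $N_0$ prime to any given finite set of primes $p\ge5$.
\end{rem}

\section{Variants}\label{sec:variants}

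\subsection{First variant}

The fields of Theorem \ref{thm:main} are wildly ramified at $2$.
Wild ramification can be avoided altogether if we allow the index three at that prime.

\begin{prop}
There exists a finite set of primes such that the Galois group of the maximal tamely ramified extension of $\Q$, unramified outside these primes and $\infty$, involves every finite group.
\end{prop}

\begin{proof}
In the proof of Theorem \ref{thm:main}, take for $E_2$ an unramified extension of $\Q_2(\mu_3,\sqrt[3]2)$, as Proposition \ref{prop:split} allows.
Then only finitely many primes ramify in $L_P$.
The ramification indices divide three at $2$, and divide two at the odd primes.
So $L_P/\Q$ is tamely ramified, and $\Gal(L_P/F)$ is open in $\Pi$.
\end{proof}

\subsection{Second variant}

Finally, we return to the question of Kataoka--Ozaki.
Their realization theorem for $S$-units \cite[Proposition 4.3]{KO} now holds inside one fixed unramified extension, for all groups of order prime to $6$ and all lattices simultaneously.
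We write $E_{K,S}$ for the $S$-unit group and $\mu(K)$ for the group of roots of unity.

\begin{prop}
Let $K_0$ be as in Theorem \ref{thm:main}.
Let $G$ be a finite group of order prime to $6$, and $C$ a $\Z[G]$-lattice such that $(C\otimes\Q)\oplus\Q$ is $\Q[G]$-free.
Then there exist a $G$-extension $K/k$ of number fields between $K_0$ and $K_0^{\ur}$, a finite set $S$ of places of $k$, and finitely generated projective $\Z[G]$-modules $P_1,P_2$ such that
\[
(E_{K,S}/\mu(K))\oplus P_1\simeq C\oplus P_2.
\]
\end{prop}

\begin{proof}
The proof of \cite[Proposition 4.3]{KO} attaches to $C$ an extension $\cG$ of $G$ by a finite abelian group $A$, with the following property.
For any unramified $\cG$-extension $L/k$, with $K=L^A$, there are a finite set $S$ and exact sequences of finitely generated $\Z[G]$-modules
\[
0\to C\to F_1\to F_2\to V\to0,\qquad 0\to E_{K,S}\to P\to F_3\to V\to0,
\]
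where the $F_i$ are free and $P$ is cohomologically trivial.

By Theorem \ref{thm:main}, we may take $L/k$ between $K_0$ and $K_0^{\ur}$.
All ramification indices of $K/\Q$ are then at most two, so $\mu(K)\subseteq\mu_{12}$.
Since $\#G$ is prime to $6$, the lattice $P/\mu(K)$ is cohomologically trivial, and hence projective.
The assertion now follows from Schanuel's lemma.
\end{proof}

\end{document}
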